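\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}
\usepackage[left=3.5cm,right=3.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}

\begin{document}
\title{Stably irrational conic bundles of small degree in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
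\begin{abstract}
We prove that a very general conic bundle of type $(d_0,d_1,d_2)$ over $\PP^n$, with $d_1\geq1$, $d_2\geq 4$ and discriminant of degree at least seven, is not stably rational. This holds for every $n\geq 2$ and in every characteristic. In characteristic zero and for large $n$ we also reach degree six, and the only types left undecided are then the three which are fibered in cubic hypersurfaces. The method works over arbitrary bases, and reduction modulo two gives examples over $\mathbb Q$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection*{Stable rationality of conic bundles}
A variety is stably rational if its product with some projective space is rational. Since the work of Artin and Mumford \cite{AM}, conic bundles have been the main testing ground for this notion. The basic families over $\PP^n$ are given by an equation
\begin{equation}\label{eq:type}
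\sum_{0\leq i\leq j\leq 2}s_{ij}\,y_iy_j=0,\qquad s_{ij}\in \HH^0\Big(\PP^n,\mathcal O\Big(\frac{d_i+d_j}{2}\Big)\Big),
\end{equation}
where $0\leq d_0\leq d_1\leq d_2$ have the same parity. We call $(d_0,d_1,d_2)$ the type. The discriminant has degree $d_0+d_1+d_2$.

Over $\PP^2$ and away from characteristic two, Hassett, Kresch and Tschinkel \cite{HKT} showed that a very general conic bundle with discriminant of degree at least six is not stably rational. Ambrosi and Ancona observed that, in characteristic two, double lines among the fibers produce an obstruction which is easy to check. They deduced the following.

\begin{theorem}\cite[Theorem 1.4]{AA}\label{thm:AA}
In characteristic zero or two, a very general conic bundle over $\PP^2$ of type $(0,2,6)$ or $(1,1,5)$ has no decomposition of the diagonal.
\end{theorem}

In \cite[Section 8]{AA} they express the hope that conic bundles of fixed small degree might give examples in any dimension. There are examples over $\PP^3$ \cite{ABBP}. For arbitrary $n$, Abban and Okada \cite{AO} treat conic bundles whose anticanonical class is not ample, a condition which forces the degree to grow with $n$.

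For hypersurfaces, the dependence on the dimension has just been removed: by Hotchkiss \cite{Hot} in degree at least five, by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for quartics, and by Liang and Xu \cite{LX} in characteristic two. The last paper also treats products of projective spaces. In $\PP^n\times\PP^2$ with $n$ arbitrary it requires bidegree at least $(4,4)$, which excludes conic bundles.

\subsection*{Conic bundles in every dimension}
We show that small degrees suffice, whatever the dimension of the base.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. Let $k$ be an algebraically closed field, let $n\geq 2$, and let $X$ be a very general conic bundle over $\PP^n_k$ of type $(d_0,d_1,d_2)$, with $d_1\geq 1$ and $d_2\geq 4$. Suppose that one of the following conditions is satisfied.
\begin{enumerate}
\item The type is not $(0,2,4)$, that is, the discriminant has degree at least seven.
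\item The field $k$ has characteristic zero and $n\geq n_0$.
\end{enumerate}
Then $X$ has no decomposition of the diagonal. In particular it is neither stably rational nor retract rational.
\end{theorem}

For large $n$ this gives a classification, up to cubics.

\begin{corollary}\label{cor:class}
In characteristic zero and for $n$ large, let $X$ be a very general conic bundle over $\PP^n$ of type $(d_0,d_1,d_2)$.
\begin{enumerate}
\item If $d_1=0$ or $d_2\leq 2$, then $X$ is rational.
\item If $d_2=3$, then $X$ is birational to a fibration in cubic hypersurfaces over a point, over $\PP^1$ or over $\PP^2$.
\item In all other cases $X$ is not stably rational.
\end{enumerate}
\end{corollary}

We do not decide case (2). It contains the type $(1,1,3)$, which is birationally the general cubic of dimension $n+1$. Its stable rationality is open for $n\geq3$; for $n=2$ see \cite{EGFS}. Thus the degree six cannot be lowered in these families without solving the problem for cubics. We have not computed $n_0$.

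\subsection*{Comparison with the case of hypersurfaces}
We use the specialization method \cite{Voi,CTP}, in the form for nonproper families due to Lange and Schreieder \cite{LS}. The special fibers are perturbations of subforms of Pfister forms. This idea is Schreieder's \cite{Sch}, and a criterion in terms of convex geometry, close in spirit to Theorem \ref{thm:criterion}, is given in \cite{LX}. The idea of reaching such a fiber by a weighted rescaling around a nonlinear subvariety comes from \cite{BBPZ}. Among our types, $(2,2,4)$ is the closest to that paper, since it consists of quartics which are singular along a line.

Two ingredients are added here. The first is a way of imposing quadratic relations one at a time, by quartic equations, while prescribing the coefficient which each relation contributes to the limit (Lemma \ref{lem:operations}). This lets us invert all the coordinates of a torus and keep two variables of degree two. It proves part (1) of Theorem \ref{thm:main} with equations defined over $\ZZ$.

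The second is needed for the type $(0,2,4)$, whose equation is $w^2+(\text{quartic})=0$. The constructions just mentioned start from the square of a quadric. Together with $w^2$, this square forms a hyperbolic plane, and the limit becomes rational. We start instead from a quadratic form attached to a Gushel--Mukai sixfold, which is anisotropic for Hodge-theoretic reasons. By a theorem of Hoffmann it embeds in a Pfister form over some field extension, and Lemma \ref{lem:operations} builds that extension inside the degeneration.

\subsection*{Applications}
The construction is local on the base, so neither projective space nor a split bundle is needed.

\begin{theorem}\label{thm:base}
Let $B$ be a smooth projective connected variety of dimension at least two over an algebraically closed field. Let $\mathcal E$ be a vector bundle of rank three and $\mathcal L$ a line bundle on $B$. Suppose that $S^2(\mathcal E^\vee)\otimes\mathcal L\otimes\mathcal A^{-4}$ is globally generated for some very ample line bundle $\mathcal A$. Then the geometric generic conic bundle in $\PP(\mathcal E)$ with values in $\mathcal L$ is smooth and has no decomposition of the diagonal.
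\end{theorem}

In characteristic two the obstruction needs no transcendental parameter. This gives examples over $\mathbb Q$; one is written out in Example \ref{ex:explicit}.

\begin{theorem}\label{thm:Q}
Fix $n\geq2$ and a type as in Theorem \ref{thm:main}(1). There are an explicit equation \eqref{eq:type} with integer coefficients and an explicit power of $2$ such that every congruent equation with smooth total space defines a variety which is not stably rational over $\CC$.
\end{theorem}

\subsection*{Organization of the paper}
After the conventions of Section 2, Section 3 collects elementary facts on types. Section 4 is about symbols and valuations. It is used in Section 5, where the criterion for the special fiber is proved. Section 6 explains how to reach these fibers from equations of low degree, and Section 7 draws the consequences for the diagonal. Section 8 gives the equations which prove Theorems \ref{thm:main}(1), \ref{thm:base} and \ref{thm:Q}. Section 9 treats the discriminant of degree six.

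\section{Notation and conventions}
\begin{enumerate}
\item The field $k$ is algebraically closed, of any characteristic unless otherwise stated. Valuations on extensions of the ground field are trivial on the ground field.
\item A conic bundle \eqref{eq:type} is very general if the coefficients of the $s_{ij}$ are algebraically independent over the prime field. As in \cite{AA}, conic bundles need not be flat.
\item We write $K_m(L)/2$ for the Milnor $K$-theory modulo two of a field $L$. If $L\supset k$, then $\{-1\}=0$ and $\{f,f\}=0$ in this ring.
\item For $x=(x_1,\dots,x_r)$ and $a\in\ZZ^r$ we put $x^a=\prod x_i^{a_i}$. The class of this monomial is $a$ modulo $2$. Subsets of $\{1,\dots,r\}$ are identified with vectors in $\{0,1\}^r$.
\item For an integral $k$-variety $U$, we write $\delta_U\in\CH_0(U_{k(U)})$ for the class of the generic point. If $U$ is smooth and proper, it has a decomposition of the diagonal if $\delta_U$ is the class of a $k$-point. This is equivalent to universal $\CH_0$-triviality and follows from retract rationality, hence from stable rationality \cite[Proposition 1.4 and Lemme 1.5]{CTP}. It is insensitive to extensions of algebraically closed fields.
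\end{enumerate}

\section{Types of conic bundles}
In this section we pass to affine equations and dispose of the smallest types.

\begin{definition}
A polynomial in $n+2$ variables is of type $(d_0,d_1,d_2)$ with respect to two of its variables $(y_0,y_1)$ if it can be written $\sum_{i\leq j}s_{ij}y_iy_j$, where $y_2=1$ and $s_{ij}$ is a polynomial of degree at most $(d_i+d_j)/2$ in the other $n$ variables.
\end{definition}

Such a polynomial is the equation of an affine chart of a conic bundle \eqref{eq:type}.

\begin{remark}\label{rem:four}
A polynomial of type $d$ is also of type $d'$ whenever $d'_i\geq d_i$ for all $i$. Every type in Theorem \ref{thm:main}(1) is in this sense at least one of
\[(2,2,4),\qquad(1,1,5),\qquad(0,2,6),\qquad(0,4,4).\]
\end{remark}

\begin{lemma}\label{lem:smooth}
A very general conic bundle with $d_1\geq1$ is smooth and connected. So is the geometric generic conic bundle of Theorem \ref{thm:base}.
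\end{lemma}
\begin{proof}
Connectedness holds because the base and the fibers are connected. By the usual dimension count, the generic member of a linear system is smooth on the locus where the system generates $1$-jets. In Theorem \ref{thm:base} this locus is all of $\PP(\mathcal E)$. For \eqref{eq:type} it contains $\{y_i\neq0\}$ as soon as $d_i\geq1$. If $d_0=0$, the generic member misses the remaining locus $\{y_1=y_2=0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
Part (3) is Theorem \ref{thm:main}. If $d_1=0$, then $s_{00},s_{01},s_{11}$ are constants, so there is a section contained in $\{y_2=0\}$. If $d_1\geq1$ and $d_2\leq2$, the equation defines a hyperplane or a smooth quadric in $\PP^n$ over $k(y_0,y_1)$. For $n\geq4$ it has a point by the Tsen--Lang theorem. This proves (1). The types in (2) are $(1,1,3)$, $(1,3,3)$ and $(3,3,3)$. Their affine equations are cubic over $k$, over $k(y_1)$ and over $k(y_0,y_1)$ respectively.
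\end{proof}

\section{Symbols and valuations}
This section gives conditions for a symbol to vanish along a valuation. We use Milnor $K$-theory so that all characteristics can be treated together. The first lemma is classical; we include a proof which is valid in characteristic two.

\begin{lemma}\label{lem:pfister}
Let $L\supset k$ be a field and $f_1,\dots,f_m\in L^*$. Let $c=\sum_{I\subset\{1,\dots,m\}}f^Ih_I^2$, where the $h_I\in L$ are not all zero. Then the following holds in $K_*(L)/2$.
\begin{enumerate}
\item If $c=0$, then $\{f_1,\dots,f_m\}=0$.
\item If $c\neq0$, then $\{f_1,\dots,f_m,c\}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $m$, the case $m=0$ being clear. We may assume that $\omega=\{f_1,\dots,f_{m-1}\}$ is nonzero. Write $c=c_0+f_mc_1$, where $c_0$ and $c_1$ are sums of the same kind for $f_1,\dots,f_{m-1}$. By induction they are not both zero, and $\omega\{c_i\}=0$ when $c_i\neq0$.

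If $c=0$, then $f_m=-c_0/c_1$, which gives (1). Part (2) is clear if $c_0c_1=0$. Otherwise the Steinberg relation gives
\[0=\omega\{c_0/c,f_mc_1/c\}=\omega\{c,f_mc\}=\omega\{c,f_m\}.\qedhere\]
\end{proof}

\begin{definition}
Let $\nu$ be a discrete valuation on $L\supset k$, with uniformizer $\varpi$ and residue field $\kappa$. The initial form of $f\in L^*$ is
\[\ini(f)=\overline{f\varpi^{-\nu(f)}}\;\tau^{\nu(f)}\in\kappa(\tau)^*,\]
where $\tau$ is an indeterminate. We say that $\nu$ kills $(f_1,\dots,f_m)$ if the symbol $\{\ini(f_1),\dots,\ini(f_m)\}$ vanishes in $K_m(\kappa(\tau))/2$.
\end{definition}

A valuation which kills a subfamily kills the whole family.

\begin{lemma}\label{lem:kills}
Let $f=(f_1,\dots,f_m)$ be a family in $L^*$.
\begin{enumerate}
\item If $\nu$ kills $f$, the tame symbol $\partial_\nu\{\varphi,f_1,\dots,f_m\}$ vanishes in $K_m(\kappa)/2$ for every $\varphi\in L^*$.
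\item Let $t_i=f^{a_i}h_i^2$ be finitely many elements of $L$, with the $a_i$ distinct modulo $2$. If $\nu(\sum t_i)>\min\nu(t_i)$, then $\nu$ kills $f$.
\item Let $G$ be a nonzero Laurent polynomial over $k$. If $\nu(G(f))$ is larger than the valuation of some monomial of $G(f)$, then $\nu$ kills $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
By multilinearity, a tame symbol at $\nu$ equals the tame symbol at $\tau=0$ of the initial forms. This gives (1). In (2), the initial forms of the terms of minimal valuation add up to zero, and Lemma \ref{lem:pfister}(1) applies.

In (3), the monomials of minimal valuation give a nontrivial algebraic relation over $k$ between the $\ini(f_i)$. So these generate a field of transcendence degree at most $m-1$. By the Tsen--Lang theorem, the form $\sum\ini(f)^Ih_I^2$ in $2^m$ variables has a nontrivial zero over that field. We conclude again by Lemma \ref{lem:pfister}(1).
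\end{proof}

\section{An Artin--Mumford criterion for affine quadric bundles}
In this section we construct the special fibers of our degenerations. The property we need is the following; its effect on the diagonal is explained in Section 7.

\begin{definition}\label{def:AM}
A smooth integral variety $U$ over an algebraically closed field is obstructed if it carries units $f_1,\dots,f_m$ with the following properties.
\begin{enumerate}
\item The symbol $\{f_1,\dots,f_m\}$ is nonzero modulo two over the function field of $U$.
\item If $(L,\nu)$ is a discretely valued field and a point of $U(L)$ does not extend to the valuation ring, then $\nu$ kills the values of $(f_1,\dots,f_m)$ at this point.
\end{enumerate}
\end{definition}

Let $T$ be a torus with coordinates $x_1,\dots,x_r$. We also allow the following auxiliary data, which will only be used in Section 9:
\begin{itemize}
\item a smooth integral affine $k$-variety $S$, and generators $\sigma_1,\dots,\sigma_e$ of the algebra $\mathcal O(S)$;
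\item units $f_1,\dots,f_m$ on $S$ whose symbol is nonzero in $K_m(k(S))/2$;
\item a quadratic form $q(E')=\sum_If^Ih_I(E')^2$ in finitely many variables $E'$, where the $h_I$ are linear forms over $\mathcal O(S)$ which generate the module of all linear forms.
\end{itemize}
In characteristic two we assume that these data are trivial: $S$ is a point, $e=m=0$, and there is no variable $E'$. Given nonzero Laurent polynomials $G_i(x)$ and $l\geq2$, consider over $S\times T$ the equation
\begin{equation}\label{eq:ref}
q(E')+\sum_{j=1}^lx^{a_j}E_j^2+x^bE_l+\lambda\Big(\sum_ix^{c_i}G_i(x)^2+\sum_{i=1}^ex^{c'_i}\sigma_i^2\Big)=0.
\end{equation}
Here $\lambda$ is an indeterminate and the ground field is the algebraic closure $k'$ of $k(\lambda)$. In characteristic two one may also take $\lambda=1$ and $k'=k$.

\begin{theorem}\label{thm:criterion}
Suppose that the exponents in \eqref{eq:ref} satisfy the following conditions.
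\begin{enumerate}
\item The $a_j$, $c_i$ and $c_i'$ are pairwise distinct modulo $2$. If there are variables $E'$, they are also nonzero modulo $2$.
\item The point $2b-a_l$ lies in the interior of the convex hull in $\mathbb R^r$ of the points $c_i+2g$, where $x^g$ runs over the monomials of $G_i$.
\end{enumerate}
Then the open subset $U$ of \eqref{eq:ref} on which $2x^{a_l}E_l+x^b\neq0$ is obstructed.
\end{theorem}
\begin{proof}
The function $2x^{a_l}E_l+x^b$ is the derivative of the equation with respect to $E_l$, so $U$ is smooth over $S\times T$. Its generic fiber is geometrically integral. Indeed, in characteristic two it is geometrically a cylinder over a parabola. Otherwise, after completing the square, it is open in a nonzero level set of a quadratic form of rank at least two. Hence $U$ is smooth and integral. The units $(f,x)$ satisfy the two conditions of Definition \ref{def:AM} by Lemmas \ref{lem:nonzero} and \ref{lem:boundary} below.
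\end{proof}

\begin{remark}
In characteristic two and for $l=2$, equation \eqref{eq:ref} is a conic bundle over $T$ whose only mixed term is $x^bE_l$. Condition (2) makes this term negligible along the toric boundary, so that the limit conics there are double lines. In this sense the theorem is a relative of the criterion of \cite{AA}.
\end{remark}

\begin{lemma}\label{lem:nonzero}
The symbol $\{f_1,\dots,f_m,x_1,\dots,x_r\}$ is nonzero in $K_{m+r}(k'(U))/2$.
\end{lemma}
\begin{proof}
In characteristic two, $d\log$ factors through $K_r/2$. The form $\bigwedge_i d\log x_i$ is nonzero on $U$ because $U\to T$ is smooth.

Suppose that the characteristic is not two, and put $L=k(S\times T)$. Taking residues along the $x_i$ shows that the symbol is nonzero over $L$. If it vanishes over $k'(U)$, it does so over $k''(U)$ for some finite extension $k''$ of $k(\lambda)$. Completion at a place above $\lambda=0$ embeds $k''$ in $k((\tau))$. Let $Q$ be the affine quadric defined by \eqref{eq:ref} over $L((\tau))$. Modulo $\tau$ the origin is a smooth point, so $Q$ has a smooth rational point by Hensel's lemma. Its function field, which contains $k''(U)$, is therefore purely transcendental over $L((\tau))$. But $K_*(L)/2$ injects into the $K$-theory modulo two of such a field, by specialization. This is a contradiction.
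\end{proof}

\begin{lemma}\label{lem:boundary}
If a point of $U$ over a discretely valued field $(L,\nu)$ does not extend to the valuation ring, then $\nu$ kills $(f,x)$.
\end{lemma}
\begin{proof}
Consider the terms
\begin{equation}\label{eq:terms}
f^Ih_I(E')^2,\qquad x^{a_j}E_j^2,\qquad\lambda x^{c_i}G_i^2,\qquad\lambda x^{c'_i}\sigma_i^2.
\end{equation}
They are squares times monomials in $(f,x)$ of distinct classes, and their sum is $-x^bE_l$. Let $\mu\leq\infty$ be the minimum of their valuations. If $\nu(x^bE_l)>\mu$, we conclude by Lemma \ref{lem:kills}(2). So assume that $\nu(x^bE_l)\leq\mu$. Then
\begin{equation}\label{eq:mu}
\mu\geq\nu(x^{2b-a_l}).
\end{equation}
This is clear if $E_l=0$, and otherwise follows from $(x^bE_l)^2=x^{2b-a_l}\cdot x^{a_l}E_l^2$.

Suppose first that some $\nu(x_j)$ is nonzero. By condition (2), some $G_i$ has a monomial $x^g$ with $\nu(x^{c_i+2g})<\nu(x^{2b-a_l})$. By \eqref{eq:mu} we get $\nu(x^g)<\nu(G_i)$, and Lemma \ref{lem:kills}(3) shows that $\nu$ kills $x$.

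Suppose now that all the $x_j$ are units. Then $\mu\geq0$, so the $E_j$ and the $\sigma_i$ are integral. Hence the $f_i$ are units, the $h_I(E')$ are integral, and so is $E'$. Thus the point extends to the hypersurface \eqref{eq:ref}. As it does not extend to $U$, we have $2x^{a_l}E_l+x^b=0$ in the residue field. It follows that $E_l$ is a unit and that $x^{a_l}E_l^2+x^bE_l$ has the same reduction as $-x^{a_l}E_l^2$. After changing the sign of this one term, the sum of the terms \eqref{eq:terms} has positive valuation, while $\mu=0$. Since $-1$ is a square, Lemma \ref{lem:kills}(2) applies.
\end{proof}

\section{Lowering the degree}
The equations \eqref{eq:ref} have large degree when $r$ is large. The aim of this section is to obtain them as limits of equations of bounded degree. The rescaling in Proposition \ref{prop:rescale} follows \cite[Section 4]{BBPZ}. Polynomials have coefficients in a ring $A$, which will be $\ZZ$ or $\CC$.

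\subsection*{Chains}
\begin{definition}
A chain in $\Aff^N_A$ consists of the following.
\begin{itemize}
\item A family $\rho'=(\rho_1',\dots,\rho_c')$ of polynomials, possibly empty, and $g_0=q_0(\rho')$, where $q_0$ is a quadratic form with polynomial coefficients.
\item Polynomials $\rho_j,g_j,\alpha_j$, for $1\leq j\leq l$, such that
\[g_j\equiv\alpha_j\rho_j^2\pmod{\rho',\rho_1,\dots,\rho_{j-1}}.\]
\end{itemize}
We call $(\rho_j,g_j)$ a link and $\alpha_j$ its coefficient. The center is the zero scheme $Z$ of $(\rho',\rho)\colon\Aff^N\to\Aff^{c+l}$. The chain is smooth if this map is smooth along $Z$. Given two further polynomials $\beta,\gamma$ and a scalar $\lambda$, the limit equation is the function
\[\Phi=q_0(E')+\sum_{j=1}^l\alpha_jE_j^2+\beta E_l+\lambda\gamma\qquad\text{on }Z\times\Aff^{c+l}.\]
\end{definition}

Let $R$ be a discrete valuation ring over $A$, with uniformizer $t$ and fraction field $K$, and let $\lambda\in R$. Put $w_j=3^{l-j}$ for $0\leq j\leq l$, put $M=2w_0$, and define
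\begin{equation}\label{eq:F}
F=\sum_{j=0}^lt^{M-2w_j}g_j+t^{M-1}\beta\rho_l+t^M\lambda\gamma.
\end{equation}

\begin{proposition}\label{prop:rescale}
Suppose that the chain is smooth. Let $\Omega$ be an affine scheme with an \'etale map to $\Aff^N_R$ which is an isomorphism on special fibers, and let $H\in\mathcal O(\Omega)$. Let $U$ be an open subset of $\{\Phi=0\}$, over the residue field, on which $d\Phi$ does not vanish. Then there is a smooth quasi-affine $R$-scheme with special fiber $U$, whose generic fiber is open in $\{F+t^{M+1}H=0\}\subset\Omega_K$.
\end{proposition}
\begin{proof}
Let $\widetilde\Omega\subset\Omega\times\Aff^{c+l}$ be defined by $\rho'=t^{w_0}E'$ and $\rho_j=t^{w_j}E_j$. Its generic fiber is $\Omega_K$ and its special fiber is that of $Z\times\Aff^{c+l}$. It is smooth over $R$ because the chain is smooth. For $i<j$ we have $w_i>2w_j$. Hence $t^{-2w_j}g_j$ is regular on $\widetilde\Omega$ and reduces to $\alpha_jE_j^2$, or to $q_0(E')$ if $j=0$. Therefore $t^{-M}(F+t^{M+1}H)$ is regular and reduces to $\Phi$. Its zero scheme is smooth over $R$ along $U$. Take the smooth locus, and remove the complement of $U$ from the special fiber.
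\end{proof}

\subsection*{Quartic links}
We say that a function on the center is linear, respectively quadratic, if it is the restriction of a polynomial of degree at most one, respectively two. New variables may be added to a chain at any time.

\begin{lemma}\label{lem:operations}
A chain can be extended by a link $(\rho,g)$ with $\deg g\leq4$ in each of the following ways.
\begin{enumerate}
\item[(V)] Let $\alpha$ be quadratic and $v$ a new variable. Take $\rho=v$, with coefficient $\alpha$.
\item[(M)] Let $x,x',\ell,e$ be linear, with $xx'=1$ on the center, and let $p$ be a new variable. Take $\rho=p-x\ell$, with coefficient $ex'$. This makes $x\ell$ linear.
\item[(R)] Let $\ell_1,\ell_2,\ell_3$ be linear, and let $\alpha$ be such that $\alpha$, $\alpha\ell_1$ and $\alpha\ell_1^2$ are quadratic. Take $\rho=\ell_1\ell_2-\ell_3$, with coefficient $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
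Write $[\,\cdot\,]$ for a representative of degree at most two. In the three cases, take for $g$ the polynomial
\[[\alpha]v^2,\qquad e(x'p^2-2\ell p+x\ell^2),\qquad[\alpha\ell_1^2]\ell_2^2-2[\alpha\ell_1]\ell_2\ell_3+[\alpha]\ell_3^2.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:torus}
Suppose that two variables satisfy $x_1x_1'=1$ on the center, and let $r\geq1$. By adding $3(r-1)$ variables and links of degree at most four, one can multiply the center by a torus with coordinates $x_2,\dots,x_r$, in such a way that all the $x_i$ and $x_i'=x_i^{-1}$ are variables. The new coefficients are $x_{i+1}/x_i$ and $x_i$, for $1\leq i<r$. Smoothness is preserved.
\end{lemma}
\begin{proof}
For $i=1,\dots,r-1$, add variables $x_{i+1},p_i,x_{i+1}'$. Impose $p_i=x_ix_{i+1}$ by (M), with $e=x_{i+1}$. Then $x_ix_{i+1}^2=p_ix_{i+1}$ is quadratic, so (R) imposes $x_{i+1}x_{i+1}'=1$ with coefficient $x_i$.
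\end{proof}

\section{Specialization of the diagonal}
In this section we show that an obstructed special fiber rules out a decomposition of the diagonal. The argument combines the pairing of Merkurjev \cite{Mer} with the specialization used in \cite{Sch,LS}.

\begin{proposition}\label{prop:delta}
If $U$ is an obstructed $k$-variety, then $\delta_U\neq0$.
\end{proposition}
\begin{proof}
Put $L=k(U)$. For a closed point $P$ of $U_L$, let
\[\theta(P)=N_{L(P)/L}\{f_1(P),\dots,f_m(P)\}\in K_m(L)/2,\]
and extend $\theta$ linearly to zero-cycles. Its value on the generic point is nonzero, so it suffices to show that $\theta$ respects rational equivalence.

Let $C\subset U_L$ be a closed integral curve, $\varphi\in L(C)^*$, and $\overline C$ the regular proper model of $C$. The reciprocity law \cite[Proposition 2.2]{Ros} gives
\[\sum_{P\in\overline C}N_{L(P)/L}\,\partial_P\{\varphi,f_1,\dots,f_m\}=0.\]
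The points lying over $C$ contribute $\theta(\operatorname{div}\varphi)$. The others contribute zero, by Definition \ref{def:AM}(2) and Lemma \ref{lem:kills}(1).
\end{proof}

\begin{theorem}\label{thm:special}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field. Let $X$ be a smooth proper geometrically connected $K$-variety of positive dimension. Suppose that an open subset of $X$ is the generic fiber of a smooth quasi-affine $R$-scheme $\mathcal U$ whose special fiber $U$ is obstructed. Then $X_{\overline K}$ has no decomposition of the diagonal.
\end{theorem}
\begin{proof}
Suppose that it has one. A finite extension of $K$ does not change $U$. We may therefore assume that $X$ is universally $\CH_0$-trivial over $K$ and has a $K$-point outside $\mathcal U_K$. The generic point is rationally equivalent to this point, so its class vanishes in $\CH_0(\mathcal U_{K(X)})$.

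The local ring $O$ of $\mathcal U$ at the generic point of $U$ is a discrete valuation ring with fraction field $K(X)$. The scheme $\mathcal U_O$ has a tautological section. Its specialization map \cite[\S20.3]{Ful} thus sends the class of the generic point to $\delta_U$. Hence $\delta_U=0$, contradicting Proposition \ref{prop:delta}.
\end{proof}

\begin{definition}
A model of type $d$ in dimension $n$ over $A$ is a smooth chain in $\Aff^{n+2}_A$, together with $\beta$ and $\gamma$, with the following properties.
\begin{enumerate}
\item All the $g_j$, as well as $\beta\rho_l$ and $\gamma$, are of type $d$ with respect to one pair of variables.
\item Over every algebraically closed field over $A$, the center has an open subset $S\times T$ above which the limit equation is as in Theorem \ref{thm:criterion}.
\end{enumerate}
\end{definition}

\begin{corollary}\label{cor:model}
Suppose that there is a model of type $d$ in dimension $n$ over $A$, with $d_1\geq1$, and let $d'\geq d$ be a type.
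\begin{enumerate}
\item A very general conic bundle of type $d'$ over $\PP^n$ has no decomposition of the diagonal. This holds in every characteristic if $A=\ZZ$, and in characteristic zero if $A=\CC$.
\item Let $A=\ZZ$ and let $F$ be given by \eqref{eq:F} with $t=2$ and $\lambda=1$. A conic bundle of type $d'$ with smooth total space, whose equation is integral and congruent to $F$ modulo $2^{M+1}$, has no decomposition of the diagonal over $\CC$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), let $k$ be an algebraically closed field over $A$ of the required characteristic, and let $R=k'[[t]]$. Choose $H$ of type $d'$ such that the coefficients of $F+t^{M+1}H$ are algebraically independent over $k$. The resulting conic bundle is smooth by Lemma \ref{lem:smooth}. Now combine Theorem \ref{thm:criterion}, Proposition \ref{prop:rescale} with $\Omega=\Aff_R^{n+2}$, and Theorem \ref{thm:special}. For (2), argue in the same way with $R=W(\overline{\mathbb F}_2)$.
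\end{proof}

\section{Concrete examples}
In this section we write down models over $\ZZ$ for the four types of Remark \ref{rem:four} and every $n\geq2$. The family $\rho'$ is empty and $S$ is a point. Each $\rho_j$ can be solved for a variable which does not occur in the earlier ones, so all the chains are smooth.

\begin{example}[Type $(2,2,4)$, $n\geq5$]\label{ex:main}
Let $m\geq1$. Start from the link
\[\rho_1=x_1x_1'-1,\qquad g_1=\rho_1^2,\]
and apply Lemma \ref{lem:torus} to obtain $x_1,\dots,x_m$ and their inverses. Add two variables $u,s$. Then add three links (V), with variables $w,y,v$ and coefficients $s,u,us$. The link $v$ is the last one, and $\beta=us$. Put
\[C=1+u+s,\qquad D=C+\sum_{i<m}(x_i+x_i'),\]
\[\gamma=x_mD^2+2CD+x_m'C^2+x_mu^2s.\]
All these polynomials are of type $(2,2,4)$ with respect to $(y,v)$. The center contains the torus $T$ with coordinates $x_1,\dots,x_m,u,s$, on which
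\[\gamma=x_m(D+C/x_m)^2+x_ms\cdot u^2.\]

We check the two conditions of Theorem \ref{thm:criterion}. The classes which occur are those of
\[1,\qquad x_ix_{i+1},\ x_i\ \ (i<m),\qquad s,\quad u,\quad us,\qquad x_m,\quad x_ms,\]
and they are distinct. Next, $x^{2b-a_l}=us$. Write exponents with respect to $(x_m,u,s)$. The monomials of $C(1+1/x_m)$ give the vertices of the prism
\[[-1,1]\times\operatorname{conv}\{(0,0),(2,0),(0,2)\}.\]
The point $(0,1,1)$ is the center of one of its facets, and the exponent $(1,2,1)$ of $x_mu^2s$ lies strictly beyond that facet. So $(0,1,1)$ is interior to the convex hull of these seven points in $\mathbb R^3$. The remaining points are the exponents of $x_mx_i^{\pm2}$ for $i<m$. Their images in $\mathbb R^{m+2}/\mathbb R^3$ surround the origin. Hence condition (2) holds.

There are $3m+4$ variables, so $n=3m+2$. The classes of $x_1u,\dots,x_mu$ are unused, and each allows one more link (V), inserted before $v$. This gives $n=5,6$ for $m=1$ and all $n\geq8$ for $m\geq2$. For $n=7$, take $m=1$, impose $p=x_1u$ by (M) with $e=u$, and add a link (V) with coefficient $ps$. The two new classes are those of $x_1u$ and $x_1us$.
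\end{example}

\begin{example}[The other three types, $n\geq5$]\label{ex:swap}
In Example \ref{ex:main}, replace $g_1=\rho_1^2$ by $s\rho_1^2$, and replace $sw^2$ by $w^2$. The $\rho_j$ are unchanged and two classes are exchanged, so Theorem \ref{thm:criterion} still applies. The variables $w$ and $y$ occur only in $w^2$ and $uy^2$, and all degrees are at most five. So the model is of type $(1,1,5)$ and of type $(0,2,6)$ with respect to $(w,y)$. Every polynomial has degree at most two in $s$, and at most four in the other variables together. So the model is also of type $(0,4,4)$ with respect to $(w,s)$.
\end{example}

\begin{example}[$n\leq4$]\label{ex:small}
For the type $(2,2,4)$ and $n=4$, omit $w$ from Example \ref{ex:main} with $m=1$. In the remaining cases all links are of the kind (V), so a model is described by its limit equation, with $E_j$ written as $\rho_j$:
\begin{gather}
xw^2+sy^2+xs(v^2+v)+\lambda(1+x)^2(1+s)^2,\label{eq:a}\\
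w^2+xsv^2+s(y^2+xy)+\lambda x(1+x)^2(1+s)^2,\label{eq:b}\\
w^2+uy^2+us(v^2+xv)+\lambda\big(x(1+x)^2(1+s)^2+sx^2u^2\big).\label{eq:c}
\end{gather}
The torus has coordinates $(x,s)$ in the first two equations and $(x,u,s)$ in the third. In each equation the classes are distinct. In \eqref{eq:a} the point $2b-a_l=(1,1)$ is the center of $[0,2]^2$. In \eqref{eq:b} it is the center $(2,1)$ of $[1,3]\times[0,2]$. In \eqref{eq:c} it is $(2,1,1)$, which is interior to the pyramid with base $[1,3]\times\{0\}\times[0,2]$ and apex $(2,2,1)$.

Equation \eqref{eq:a} is of type $(2,2,4)$ with respect to $(y,v)$. It gives $n=3$, and $n=2$ if $w$ is omitted. The other two are of types $(1,1,5)$ and $(0,2,6)$ with respect to $(w,y)$, and of type $(0,4,4)$ with respect to $(w,s)$. They give $n=3$ and $n=4$, and \eqref{eq:b} gives $n=2$ if $v$ is omitted.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and Theorem \ref{thm:Q}]
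Apply Remark \ref{rem:four} and Corollary \ref{cor:model} to Examples \ref{ex:main}, \ref{ex:swap} and \ref{ex:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Let $n=\dim B$ and $R=k'[[t]]$. Let $F(z',y_0,y_1)$ be the polynomial \eqref{eq:F} of a model of type $(2,2,4)$ in dimension $n$, and put $\epsilon=t^{M+1}$. Choose a point $o\in B$ and an affine neighborhood $B^\circ$ on which $\mathcal E$ and $\mathcal L$ are trivial, with \'etale coordinates $z\colon B^\circ\to\Aff^n$ vanishing only at $o$.

The polynomial $\epsilon^4F(z/\epsilon,y_0,y_1)$ has coefficients in $R$. The sections of $S^2(\mathcal E^\vee)\otimes\mathcal L$ generate $4$-jets, so this polynomial is the $4$-jet at $o$ of a section $\sigma$ defined over $R$. After changing $\sigma$ by a multiple of $\epsilon^5$, we may assume that its coordinates are algebraically independent over $k$.

Let $\Omega\subset B^\circ_R\times\Aff^{n+2}$ be defined by $z=\epsilon z'$. It is \'etale over $\Aff_R^{n+2}$, with the same special fiber, and $\Omega_K$ is a chart of $\PP(\mathcal E)_K$. On $\Omega$ we have $\epsilon^{-4}\sigma=F+\epsilon H$ for a regular function $H$. We conclude by Lemma \ref{lem:smooth}, Proposition \ref{prop:rescale} and Theorem \ref{thm:special}.
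\end{proof}

\begin{example}\label{ex:explicit}
When $g_j=\alpha_j\rho_j^2$ for all $j$, the proof of Proposition \ref{prop:rescale} works with all weights equal to one and $M=2$. This is the case in Example \ref{ex:swap} with $m=1$. Use affine coordinates $x,x',u,s,v$ on $\PP^5$, and consider
\begin{multline*}
w^2+uy^2+s(xx'-1)^2+us(v^2+2v)\\+4(x+x'+2)(1+u+s)^2+4xu^2s.
\end{multline*}
A conic bundle of type $(1,1,5)$ or $(0,2,6)$ over $\PP^5_{\mathbb Q}$, with smooth total space and equation congruent to this one modulo $8$, is not stably rational over $\CC$.
\end{example}

\section{Discriminant of degree six}
In this section $k=\CC$, and we construct models of type $(0,2,4)$ in all large dimensions. The term $w^2$ already occupies the trivial class, so the chain cannot begin with the square of a quadric. We first find another beginning. We use freely the basic theory of quadratic forms, for which we refer to \cite{EKM}.

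\subsection*{An anisotropic form}
Let $\Theta$ be a very general quadratic form on $\bigwedge^2\CC^5$. The double cover $W$ of $\Gr(2,5)$ with equation $w^2+\Theta=0$ is a very general Gushel--Mukai sixfold. The pull-back of $\HH^6(\Gr(2,5),\ZZ)$ is a primitive sublattice of $\HH^6(W,\ZZ)$. Its orthogonal complement is of K3 type, with dominant period map \cite[Sections 3 and 5]{DK}. Consequently, every integral Hodge class in $\HH^6(W,\ZZ)$ is pulled back from $\HH^6(\Gr(2,5),\ZZ)$.

Put $\xi=(1,\xi_1,\dots,\xi_4)$ and define, over $\CC[\xi_1,\dots,\xi_4]$,
\[q_0(E_0',\dots,E_4')=E_0'^2+\Theta\big(\xi\wedge(0,E_1',\dots,E_4')\big).\]

\begin{lemma}\label{lem:aniso}
There is a polynomial $a\in\CC[\xi]$ such that $q_0\perp\langle a\rangle$ is anisotropic over $\CC(\xi)$.
\end{lemma}
\begin{proof}
We first show that $q_0$ is anisotropic. Let $\widetilde W\to W$ be the pull-back of the universal line over $\Gr(2,5)$. The generic fiber of $\widetilde W\to\PP^4$ is the quadric $q_0=0$. A point on it would give a cycle of codimension three in $\widetilde W$, of degree one on a general fiber $Q$. By the projective bundle formula, its class is $\Gamma+h\Gamma'$, where $h$ is the hyperplane class of $\PP^4$ and $\Gamma,\Gamma'$ are integral Hodge classes on $W$. The class $h$ vanishes on $Q$. The class $\Gamma$ comes from the Grassmannian, and $Q$ has degree two over its image there. So the degree is even, a contradiction.

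Let $d$ be the determinant of $q_0$. If $q_0\perp\langle d\rangle$ is anisotropic, take $a=d$. Otherwise $q_0\simeq\langle d\rangle\perp q'$, where $q'$ has dimension four and trivial determinant. Then $q'$ is similar to a $2$-fold Pfister form, so $q_0$ is contained in a form $\pi$ similar to a $3$-fold Pfister form. If $\pi$ were isotropic it would be hyperbolic, and its five-dimensional subform $q_0$ would be isotropic. Hence we can take for $a$ a nonzero value of the orthogonal complement of $q_0$ in $\pi$, multiplied by a square to clear denominators.
\end{proof}

We will also need the following result.

\begin{theorem}\cite[Main Lemma]{Hof}\label{thm:hoffmann}
Let $q$ be an anisotropic quadratic form over a field $L$ of characteristic different from two. There is an extension $L'/L$ over which $q$ is a subform of an anisotropic Pfister form $\sum_If^Ih_I^2$.
\end{theorem}

We may take $L'$ finitely generated over $L$. The symbol $\{f_1,\dots,f_m\}$ is nonzero in $K_m(L')/2$, because by the Arason--Pfister theorem an anisotropic $m$-fold Pfister form does not lie in the $(m+1)$-st power of the fundamental ideal.

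\subsection*{Construction of the model}
\begin{proposition}\label{prop:sextic}
For all large $n$ there is a model of type $(0,2,4)$ in dimension $n$ over $\CC$.
\end{proposition}
\begin{proof}
Start from variables $w,\xi_1,\dots,\xi_4,\eta_0,\dots,\eta_4$, with
\[\rho'=(w,\eta_1-\eta_0\xi_1,\dots,\eta_4-\eta_0\xi_4),\qquad g_0=q_0(\rho')=w^2+\Theta(\xi\wedge\eta).\]
We extend this chain in four steps, using Lemma \ref{lem:operations}. The variable $w$ will not appear again.

\emph{Step 1: a first pair of inverse variables.} In this step, each use of (M) takes a new variable as its multiplier $e$. Put $\xi_0=1$. For $i=1,\dots,4$ in turn, we invert $\xi_i$ as follows. If $i>1$, first make $\xi_{i-1}\xi_i$ linear by (M). Then
\[\eta_{i-1}\xi_i^2=\eta_i\cdot(\xi_{i-1}\xi_i)\]
is quadratic on the center. So we can add a variable $\xi_i'$ and impose $\xi_i\xi_i'=1$ by (R), with coefficient $\eta_{i-1}=\eta_0\xi_{i-1}$.

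Now (M) allows us to multiply any linear function by any $\xi_i$. Add variables $x_1,x_1'$, and make $a$ and $ax_1$ linear, where $a$ is given by Lemma \ref{lem:aniso}. Then impose $x_1x_1'=1$ by (R), with coefficient $a$.

The chain is smooth, with center $S_0\times\mathbb G_m$. Here $x_1$ is the coordinate of $\mathbb G_m$, and $S_0$ is open in the affine space whose coordinates are $\xi_1,\dots,\xi_4$, $\eta_0$ and the multipliers $e_1,e_2,\dots$. The quadratic part of the limit equation so far is defined over $S_0$, and has the shape
\[q=q_0\perp\langle a\rangle\perp\eta_0\langle1,\xi_1,\xi_2,\xi_3\rangle\perp\langle e_1/\xi_{i_1},e_2/\xi_{i_2},\dots\rangle.\]
It is anisotropic over $\CC(S_0)$. This follows from Lemma \ref{lem:aniso} by taking residue forms at the $e_j$ and then at $\eta_0$.

\emph{Step 2: the variety $S$.} Apply Theorem \ref{thm:hoffmann} to $q$. By the primitive element theorem, $L'$ is the function field of an integral hypersurface $\{P=0\}$ in the product of $S_0$ with an affine space. Choose a polynomial $\varphi$ such that, on the nonempty open set $S=\{P=0,\ \varphi\neq0\}$, the following holds: $dP$ does not vanish, the $f_i$ are units, and the embedding of $q$ in the Pfister form is regular and split injective. Then $(S,f,q)$ is as in Section 5.

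Compute $P$ and $\varphi$ by additions and multiplications, with a new variable for the result of each multiplication. Add a variable $\varphi'$ and the equations $P=0$ and $\varphi\varphi'=1$. This presents $S$, inside the product of $S_0$ with an affine space, by finitely many equations
\begin{equation}\label{eq:program}
\ell_1\ell_2=\ell_3,\qquad\deg\ell_i\leq1,
\end{equation}
whose differentials are independent along $S$. Add the new variables to the chain. Let $\sigma_1,\dots,\sigma_e$ be variables which generate $\mathcal O(S)$.

\emph{Step 3: imposing the equations of $S$.} Take $r$ large and apply Lemma \ref{lem:torus} to obtain $x_1,\dots,x_r$ and their inverses. To each equation \eqref{eq:program} assign three indices $i,j,h$, no two of them consecutive. Different equations receive disjoint triples, and the indices $1$ and $r$ are avoided. Make $x_i\ell_1$ and $x_j\ell_1$ linear by (M), with multiplier $x_h$. Then $x_ix_j$, $x_ix_j\ell_1$ and $x_ix_j\ell_1^2$ are quadratic, so (R) imposes the equation with coefficient $x_ix_j$. The three new coefficients are monomials in $x$, of the classes of $x_ix_h$, $x_jx_h$ and $x_ix_j$.

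The resulting chain is smooth and its center is $S\times T$, where $T$ has coordinates $x_1,\dots,x_r$.

\emph{Step 4: the last terms.} Add a last link (V), with variable $y$ and coefficient $x_1x_r$, and put
\[\beta=x_1x_r,\qquad\gamma=x_r\Big(\sum_{i=1}^r(x_i+x_i')\Big)^2+\sum_{i=1}^ex_1x_{i+2}\,\sigma_i^2,\]
where we assume that $r>e+4$. The limit equation is of the form \eqref{eq:ref}, the links of Step 1 being counted in $q$. The classes introduced in Steps 3 and 4 are nonzero and distinct. Let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $\ZZ^r$. The point $2b-a_l=\varepsilon_r+\varepsilon_1$ is interior to the convex hull of the points $\varepsilon_r\pm2\varepsilon_i$. So both conditions of Theorem \ref{thm:criterion} hold.

All the polynomials have degree at most four. The variable $w$ occurs only in $w^2$, and $y$ only in $x_1x_ry^2$ and $x_1x_ry$. Thus the model is of type $(0,2,4)$ with respect to $(w,y)$.

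Finally, increasing $r$ by one increases $n$ by three. The classes of $x_1x_{e+3}$ and $x_1x_{e+4}$ are unused, so we may also insert one or two links (V) before $y$. This gives every large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By part (1), only the type $(0,2,4)$ remains. Apply Corollary \ref{cor:model}(1) to Proposition \ref{prop:sextic}.
\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[AA25]{AA}
Emiliano Ambrosi and Giuseppe Ancona.
\newblock An Artin--Mumford criterion for conic bundles in characteristic two.
\newblock arXiv:2503.12979, 2025.

\bibitem[ABBP20]{ABBP}
Asher Auel, Christian B\"ohning, Hans-Christian Graf von Bothmer, and Alena Pirutka.
\newblock Conic bundle fourfolds with nontrivial unramified Brauer group.
\newblock {\em J. Algebraic Geom.}, 29(2):285--327, 2020.

\bibitem[AM72]{AM}
Michael Artin and David Mumford.
\newblock Some elementary examples of unirational varieties which are not rational.
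\newblock {\em Proc. London Math. Soc. (3)}, 25:75--95, 1972.

\bibitem[AO18]{AO}
Hamid Abban and Takuzo Okada.
\newblock Stable rationality of higher dimensional conic bundles.
\newblock {\em \'Epijournal G\'eom. Alg\'ebrique}, 2, 2018. arXiv:1612.04206.

\bibitem[BBPZ26]{BBPZ}
Christian B\"ohning, Hans-Christian Graf von Bothmer, Alena Pirutka, and Zhijia Zhang.
\newblock Stable irrationality of quartic hypersurfaces.
\newblock arXiv:2611.15702, 2026.

\bibitem[CTP16]{CTP}
Jean-Louis Colliot-Th\'el\`ene and Alena Pirutka.
\newblock Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 49(2):371--397, 2016.

\bibitem[DK19]{DK}
Olivier Debarre and Alexander Kuznetsov.
\newblock Gushel--Mukai varieties: linear spaces and periods.
\newblock {\em Kyoto J. Math.}, 59(4):897--953, 2019.

\bibitem[EGFS25]{EGFS}
Philip Engel, Olivier de Gaay Fortman, and Stefan Schreieder.
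\newblock Matroids and the integral Hodge conjecture for abelian varieties.
\newblock arXiv:2507.15704, 2025.

\bibitem[EKM08]{EKM}
Richard Elman, Nikita Karpenko, and Alexander Merkurjev.
\newblock {\em The algebraic and geometric theory of quadratic forms}.
\newblock American Mathematical Society, 2008.

\bibitem[Ful98]{Ful}
William Fulton.
\newblock {\em Intersection theory}.
\newblock Springer-Verlag, second edition, 1998.

\bibitem[HKT16]{HKT}
Brendan Hassett, Andrew Kresch, and Yuri Tschinkel.
\newblock Stable rationality and conic bundles.
\newblock {\em Math. Ann.}, 365:1201--1217, 2016.

\bibitem[Hof95]{Hof}
Detlev W. Hoffmann.
\newblock Isotropy of quadratic forms over the function field of a quadric.
\newblock {\em Math. Z.}, 220:461--476, 1995.

\bibitem[Hot26]{Hot}
James Hotchkiss.
\newblock The rationality problem for hypersurfaces of degree at least five.
\newblock arXiv:2610.10509, 2026.

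\bibitem[LS24]{LS}
Jan Lange and Stefan Schreieder.
\newblock On the rationality problem for low degree hypersurfaces.
\newblock arXiv:2409.12834, 2024.

\bibitem[LX26]{LX}
Jinting Liang and Shitan Xu.
\newblock Decompositions of the diagonal of complete intersections in products of projective spaces.
\newblock arXiv:2611.18966, 2026.

\bibitem[Mer08]{Mer}
Alexander Merkurjev.
\newblock Unramified elements in cycle modules.
\newblock {\em J. Lond. Math. Soc. (2)}, 78(1):51--64, 2008.

\bibitem[Ros96]{Ros}
Markus Rost.
\newblock Chow groups with coefficients.
\newblock {\em Doc. Math.}, 1:319--393, 1996.

\bibitem[Sch19]{Sch}
Stefan Schreieder.
\newblock Stably irrational hypersurfaces of small slopes.
\newblock {\em J. Amer. Math. Soc.}, 32(4):1171--1199, 2019.

\bibitem[Voi15]{Voi}
Claire Voisin.
\newblock Unirational threefolds with no universal codimension $2$ cycle.
\newblock {\em Invent. Math.}, 201(1):207--237, 2015.

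\end{thebibliography}
\end{document}
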